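\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\sll}{\mathfrak{s}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Asymptotic Behavior of Three-Dimensional Nematic\\ Liquid Crystal Flows with Point Defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nematic liquid crystal flows with kinematic transport in a bounded three-dimensional domain, in the limit where the Ginzburg--Landau penalty becomes the constraint $|d|=1$. The equilibria then have point defects, and Simon's convergence theorem does not apply. We prove a \L ojasiewicz--Simon inequality at every harmonic map into $\Sp$ whose singularities are hedgehogs, in particular at every local minimizer of the elastic energy. It holds on a neighborhood in the energy space and requires no nondegeneracy. We deduce that the flow converges to a single equilibrium, at an algebraic rate, as soon as one of its asymptotic states has energy density less than twice that of a hedgehog. This covers all finite-energy data near any local minimizer, and arbitrary finite-energy data in an explicit class of droplets. The viscosity and the molecular shape are arbitrary.
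\medskip

\noindent\textbf{Keywords}: Liquid crystal flows, Ericksen--Leslie system, point defects, harmonic maps, uniqueness of asymptotic limit, \L ojasiewicz--Simon inequality.\\
\textbf{AMS Subject Classification}: 35B40, 35Q35, 58E20, 76A15.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^3$ be a smooth bounded domain and let $g:\partial\Omega\to\Sp$ be smooth. The starting point of this paper is the nematic liquid crystal model (cf. \cite{SL,WXL})
\begin{align}
&v_t+v\cdot\nabla v-\nu\Delta v+\nabla P=-\lambda\nabla\cdot[\nabla d\odot\nabla d+\alpha h\otimes d-(1-\alpha)d\otimes h],\label{1}\\
&\nabla\cdot v=0,\label{2}\\
&d_t+v\cdot\nabla d-\alpha(\nabla v)d+(1-\alpha)(\nabla^Tv)d=\gamma h,\label{3}
\end{align}
in $\Omega\times(0,\infty)$, with no slip and strong anchoring at the wall:
\begin{equation}
v=0,\quad d=g\ \text{ on }\partial\Omega,\qquad (v,d)|_{t=0}=(v_0,d_0).\label{4}
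\end{equation}
The unknowns are the velocity $v$, the pressure $P$ and the director $d$. The molecular field is $h=\Delta d-f_\eta(d)$, where $f_\eta(d)=\eta^{-2}(|d|^2-1)d$ is the gradient of $F_\eta(d)=\frac1{4\eta^2}(|d|^2-1)^2$. The number $\alpha\in[0,1]$ describes the shape of the molecules, and $\nu,\lambda,\gamma$ are positive. No relation between these constants is needed, and we take $\lambda=\gamma=1$ to lighten the notation. Write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and put
\[
e_\eta(d)=\tfrac12|\nabla d|^2+F_\eta(d),\qquad E_\eta(d)=\int_\Omega e_\eta(d)\,dx,\qquad E(d)=\tfrac12\|\nabla d\|^2 .
\]
The total energy $\frac12\|v\|^2+E_\eta(d)$ is dissipated at the rate $\nu\|\nabla v\|^2+\|h\|^2$.

For fixed $\eta$ the long-time behavior is well understood. Wu, Xu and Liu \cite{WXL} proved that periodic classical solutions converge to a single equilibrium at an algebraic rate. In three dimensions they assumed that the viscosity is large or that the data are close to an absolute minimizer. Global weak solutions in bounded domains were constructed by Cavaterra and Rocca \cite{CR}, and their convergence was studied by Petzeltov\'a, Rocca and Schimperna \cite{PRS}. These convergence results rest on the \L ojasiewicz--Simon inequality \cite{Si} for $E_\eta$, whose constants depend on $\eta$ in an uncontrolled way.

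The penalty, however, was introduced by Lin and Liu \cite{LL} as a substitute for the constraint $|d|=1$ of the Ericksen--Leslie theory, and $\eta$ is the very small size of a defect core. It is therefore natural to ask whether the asymptotic limit is still unique when $\eta\to0$. The equilibria become harmonic maps into $\Sp$, which in three dimensions are singular whenever $\deg g\neq0$. Simon's inequality holds near a smooth harmonic map and in a strong norm, so it says nothing here. In two dimensions, convergence results for the constrained flow were obtained by Wang and Xu \cite{WX}, and gradient inequalities are known near certain bubble trees (e.g., \cite{To04,MRS}). In three dimensions, Lin and Wang \cite{LW16} justified the limit $\eta\to0$ for the model without kinematic transport when the director lies in a hemisphere, a condition that rules out hedgehogs. We know of no gradient inequality at a harmonic map with point singularities, and of no corresponding convergence theorem, even for the harmonic map heat flow. We prove both in this paper.

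\medskip
Let $\mathbf H$ be the closure in $L^2$ of the solenoidal test fields, and let $H^1_g$ be the set of $u\in H^1(\Omega;\Sp)$ with trace $g$. For $(v_0,d_0)\in\mathbf H\times H^1_g$, a \emph{limit solution} $(v,d,\En)$ is any limit, along a sequence $\eta\to0$, of the velocities, directors and total energies of weak solutions of \eqref{1}--\eqref{4} (see Section 2.1). Limit solutions exist for all data. They satisfy \eqref{1}--\eqref{4} with
\[
|d|=1,\qquad d\times h=\nabla\cdot(d\times\nabla d),
\]
except that $\nabla d\odot\nabla d$ may be augmented by a nonnegative matrix-valued measure. The total mass of its trace is at most twice the \emph{concentrated energy}
\[
\mathcal D(t)=\En(t)-\tfrac12\|v(t)\|^2-E(d(t))\ge0 .
\]
The corresponding static objects are the following.

\begin{definition}
A \emph{configuration} is a pair $(u,\mu)$, where $u\in H^1_g$ and $\mu$ is a finite measure on $\Ob$, for which there are $\eta_k\to0$ and $u_k\in H^2(\Omega;\R^3)$ with trace $g$ such that
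\[
u_k\rightharpoonup u\ \text{in }H^1,\qquad e_{\eta_k}(u_k)\,dx\rightharpoonup\mu,\qquad \sup_k\|\Delta u_k-f_{\eta_k}(u_k)\|<\infty .
\]
Its \emph{slope} $\sll(u,\mu)$ is the infimum of $\liminf_k\|\Delta u_k-f_{\eta_k}(u_k)\|$ over all such sequences. Its \emph{mass} is $|\mu|=\mu(\Ob)$, and its \emph{density} at $a\in\Ob$ is
\[
\Theta_\mu(a)=\lim_{r\to0}\frac{\mu(B_r(a))}{4\pi r}.
\]
An \emph{asymptotic state} of a limit solution is a configuration $(u,\mu)$ of slope zero such that $|\mu|=\lim_{t\to\infty}\En(t)$ and $d(t_n)\to u$ in $L^2$ for some $t_n\to\infty$.
\end{definition}

We shall see that the density exists and that every limit solution has an asymptotic state. The normalization gives density $1$ to the hedgehog $\hat y=y/|y|$. Set
\[
A=\{\tfrac14<|y|<1\},\qquad \Hh=\{O\hat y:\ O\in O(3)\},\qquad \tau(u)=\Delta u+|\nabla u|^2u .
\]

\begin{definition}
A map $u\in H^1_g$ is a \emph{hedgehog map} with singular set $\Sigma=\{a_1,\dots,a_N\}\subset\Omega$, $N\ge0$, if $u\in H^2_{loc}(\Ob\setminus\Sigma)$, $\tau(u)\in L^2(\Omega\setminus\Sigma)$, and
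\[
\dist_{H^2(A)}\big(u(a_i+r\,\cdot),\Hh\big)\to0\quad\text{as }r\to0,\qquad i=1,\dots,N.
\]
It is a \emph{hedgehog equilibrium} if $\tau(u)=0$.
\end{definition}

A local minimizer of $E$ in the strong topology of $H^1_g$ minimizes the energy in all small balls. By Schoen and Uhlenbeck \cite{SU1,SU2} it is smooth up to the boundary apart from finitely many interior points, and by Brezis, Coron and Lieb \cite{BCL} its tangent maps belong to $\Hh$. Thus \emph{every local minimizer is a hedgehog equilibrium}.

Our main results are as follows.

\begin{theorem}\label{T1}
Let $(v,d,\En)$ be a limit solution. Suppose that one of its asymptotic states $(d_\infty,\mu)$ satisfies $\Theta_\mu<2$ on $\Ob$. Then $d_\infty$ is a hedgehog equilibrium, and there are $\theta\in(0,\frac12)$, depending only on $d_\infty$, and $C>0$ such that for all $t\ge0$
\begin{align}
\|d(t)-d_\infty\|_{L^{3/2}}&\le C(1+t)^{-\frac{\theta}{1-2\theta}},\label{rate1}\\
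\|v(t)\|+\|d(t)-d_\infty\|_{H^1}&\le C(1+t)^{-\frac{\theta}{4(1-2\theta)}}.\label{rate2}
\end{align}
Moreover, for each $\varepsilon>0$ there is a set of times $I_\varepsilon$ with
\[
|I_\varepsilon\cap(T,\infty)|\le C_\varepsilon(1+T)^{-\frac1{1-2\theta}},\qquad T\ge0,
\]
outside which $\mathcal D(t)=0$ and $d(t)$ is a hedgehog map whose singular points correspond one to one to those of $d_\infty$ and lie within $\varepsilon$ of them.
\end{theorem}

\begin{theorem}\label{T2}
Let $d_*$ be a local minimizer of $E$ in $H^1_g$. For every $\varepsilon>0$ there is $\delta>0$ such that every limit solution with $\|v_0\|+\|d_0-d_*\|_{H^1}<\delta$ satisfies
\[
\|v(t)\|+\|d(t)-d_*\|_{H^1}<\varepsilon\quad\text{for all }t\ge0
\]
and the conclusions of Theorem \ref{T1}. Its limit $d_\infty$ is a local minimizer with the same energy and the same number of singular points as $d_*$.
\end{theorem}

\begin{theorem}\label{T3}
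Let $\Omega$ be strictly convex, with outer normal $\n$. For $a\in\Ob$ put $X=(x-a)/|x-a|$, and let $X^\top$ be the part of $X$ tangent to $\partial\Omega$. Suppose that
\begin{equation}
\int_{\partial\Omega}\Big(|\nabla g|^2\,X\cdot\n+\frac{|\partial_{X^\top}g|^2}{X\cdot\n}\Big)dS<16\pi\qquad\text{for every }a\in\Ob.\label{cone}
\end{equation}
Then the conclusions of Theorem \ref{T1} hold for every limit solution, with arbitrary data in $\mathbf H\times H^1_g$. In the unit ball, \eqref{cone} holds whenever the Lipschitz constant of $g$ is less than $\sqrt{3/2}$.
\end{theorem}

All three theorems come from the next inequality.

\begin{theorem}[\L ojasiewicz--Simon inequality with point defects]\label{T4}
Let $u_*$ be a hedgehog equilibrium. There are $\theta\in(0,\frac12)$ and $\beta,C>0$ such that every configuration with $\|u-u_*\|_{L^{3/2}}\le\beta$ and $|\mu|\le E(u_*)+\beta$ satisfies
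\begin{equation}
\big|\,|\mu|-E(u_*)\big|^{1-\theta}\le C\,\sll(u,\mu).\label{LS}
\end{equation}
Consequently, for each $\delta>0$ there is $\eta_0>0$ such that
\begin{equation}
|E_\eta(u)-E(u_*)|^{1-\theta}\le C\|\Delta u-f_\eta(u)\|+\delta\label{LSeta}
\end{equation}
whenever $\eta<\eta_0$ and $u\in H^2(\Omega;\R^3)$ has trace $g$ and satisfies $\|u-u_*\|_{L^{3/2}}\le\beta$ and $E_\eta(u)\le E(u_*)+\beta$. The constants $\theta,\beta,C$ do not depend on $\eta$ or $\delta$.
\end{theorem}

There is also a purely static consequence, valid for all $\Omega$ and $g$.

\begin{corollary}\label{C1}
Let $E_{\min}=\min_{H^1_g}E$. There are $C,\kappa>0$ such that for each $u\in H^1_g$ with $E(u)\le E_{\min}+1$ there is a minimizer $u'$ with $\|u-u'\|_{H^1}\le C(E(u)-E_{\min})^\kappa$.
\end{corollary}

The value $2$ in Theorem \ref{T1} is the density of a line of concentrated energy carrying one harmonic sphere, and also of a point singularity of degree two. Below it neither can occur. We do not treat solutions all of whose asymptotic states reach density $2$, and we do not claim that $\mathcal D$ vanishes on $I_\varepsilon$.

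\medskip
Two difficulties are absent from the smooth theory. First, the defects move, and the energy is not differentiable in $H^1$ along this motion. A weakly harmonic map can have its singularity at a prescribed point \cite{Po}, so the tension field alone does not detect the force on a defect. We build an analytic chart whose coordinates include the positions and orientations of the defects. In this chart the force on each defect vanishes, and the tension controls the full differential of the energy. Second, the flow has no maximum principle and no monotonicity formula, and it is controlled only in the energy space. We show that nevertheless every configuration of small slope near $u_*$ lies in the chart. The dynamical argument then needs no regularity of the solution in time beyond the energy inequality.

Several ingredients have precedents. The use of a static monotonicity formula on time slices is due to Lin and Wang \cite{LW16}, and the extraction of a harmonic sphere from a line of concentration to Lin \cite{Lin}. Both are redone here up to the boundary and without the bound $|d|\le1$. Hardt and Lin \cite{HL} proved the stability of the singularities of minimizers. Manifolds of conically singular maps, and Jacobi operators augmented by translations, appear in the recent deformation theories of Gutwein and Langlais \cite{GL} and of Li \cite{Li}. The finite-dimensional reduction is Simon's \cite{Si} (see also \cite{Ch}), and the derivation of rates follows \cite{HJ,WXL}. Condition \eqref{cone} is modeled on the cone comparison of Ekholm, White and Wienholtz \cite{EWW}. Deducing quantitative stability from a flow, as in Corollary \ref{C1}, follows Topping \cite{To23}.

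Section 2 constructs limit solutions and collects the elliptic estimates. Section 3 classifies the configurations of density less than two. Theorem \ref{T4} is proved in Section 4, and the other results in Section 5. Section 6 contains remarks on exponential rates and on related flows.

\section{Preliminaries}

\subsection{Limit solutions}

By a weak solution of \eqref{1}--\eqref{4} we mean a pair
\[
v\in L^\infty(0,\infty;\mathbf H)\cap L^2(0,\infty;H^1_0),\qquad d\in L^\infty(0,\infty;H^1)\cap L^2_{loc}([0,\infty);H^2),
\]
weakly continuous in time, that satisfies \eqref{1} against solenoidal test fields and \eqref{3} almost everywhere. We also require
\begin{equation}
\En_\eta(t)+\int_s^tD_\eta\,dt'\le\En_\eta(s),\qquad \En_\eta=\tfrac12\|v\|^2+E_\eta(d),\quad D_\eta=\nu\|\nabla v\|^2+\|h\|^2,\label{ei}
\end{equation}
for $s=0$ and almost every $s>0$, and for all $t\ge s$. Such solutions are constructed in \cite{CR} for $v_0\in\mathbf H\cap H^1_0$ and $d_0\in H^1_g$. The approximations used there obey the energy law and converge strongly in $L^2_{loc}([0,\infty);L^2\times H^1)$, which gives \eqref{ei} as for the Navier--Stokes equations. After increasing $\En_\eta$ on a null set of positive times, we may assume that \eqref{ei} holds for all $s\le t$.

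Let $\eta_k\to0$, and let $(v_k,d_k)$ be weak solutions with data $(v_{0k},d_0)$, where $v_{0k}\to v_0$ in $\mathbf H$. Write $\En_k,D_k$ for $\En_{\eta_k},D_{\eta_k}$. From \eqref{3},
\begin{equation}
\|\partial_td_k\|_{L^{3/2}}\le \|v_k\|_{L^6}\|\nabla d_k\|+C\|\nabla v_k\|\|d_k\|_{L^6}+C\|h_k\|\le C\sqrt{D_k}.\label{dt}
\end{equation}
The stress in \eqref{1} is bounded in $L^2_{loc}([0,\infty);L^1)$. By the theorems of Aubin--Lions, Arzel\`a--Ascoli and Helly, a subsequence has the following properties:
\begin{itemize}
\item $v_k(t)\to v(t)$ in $L^2$, weakly for all $t$ and strongly for almost all $t$;
\item $d_k(t)\to d(t)\in H^1_g$ weakly in $H^1$ and strongly in $L^2$, for all $t$;
\item $\En_k(t)\to\En(t)$ for all $t$, and $\sqrt{D_k}\rightharpoonup q$ in $L^2(0,\infty)$.
\end{itemize}
Any triple $(v,d,\En)$ obtained in this way is called a limit solution. We have $\En(0)=\frac12\|v_0\|^2+E(d_0)$, and $\mathcal D(t)\ge0$ for all $t$ by lower semicontinuity. One can pass to the limit in every term of the system except $\nabla d_k\odot\nabla d_k$, which gives the equations stated in the introduction. We use only the following lemma.

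\begin{lemma}\label{slice}
For all $0\le s\le t$,
\begin{equation}
\En(t)+\int_s^tq^2\le\En(s),\qquad \|d(t)-d(s)\|_{L^{3/2}}\le C\int_s^tq.\label{q1}
\end{equation}
For almost every $t$ there is a configuration $(d(t),\mu_t)$ such that
\begin{equation}
\En(t)=\tfrac12\|v(t)\|^2+|\mu_t|,\qquad \|v(t)\|+\sll(d(t),\mu_t)\le Cq(t).\label{q2}
\end{equation}
Here $C$ depends only on $\Omega$, $g$, $\nu$ and an upper bound for $\En(0)$.
\end{lemma}

\begin{proof}
The inequalities \eqref{q1} are the limits of \eqref{ei} and \eqref{dt}. By Fatou's lemma, $\int_I\liminf_k\sqrt{D_k}\le\int_Iq$ for every bounded measurable set $I$. Hence $\liminf_k\sqrt{D_k(t)}\le q(t)$ almost everywhere. For almost every $t$, choose a subsequence that realizes this lower limit and along which $e_{\eta_k}(d_k(t))\,dx$ converges to a measure $\mu_t$. Then \eqref{q2} follows from Poincar\'e's inequality.
\end{proof}

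\subsection{Monotonicity and small-energy regularity}

Fix $\Lambda\ge1$. We call $u\in H^2(\Omega;\R^3)$ \emph{admissible} if it has trace $g$ and $h=\Delta u-f_\eta(u)$ satisfies $\|h\|\le\Lambda$. In this subsection constants depend only on $\Omega,g,\Lambda$. Balls and spheres are always intersected with the domain.

The function $(|u|-1)_+$ vanishes on $\partial\Omega$ and satisfies $-\Delta(|u|-1)_+\le|h|$. Therefore
\begin{equation}
\|u\|_{L^\infty}\le C.\label{inf}
\end{equation}
The stress $T=e_\eta(u)I-\nabla u\odot\nabla u$ satisfies $\tr T=e_\eta+2F_\eta$ and $\partial_jT_{ij}=-h\cdot\partial_iu$. So for Lipschitz vector fields $X$,
\begin{equation}
\int_\Omega T:\nabla X=\int_\Omega h\cdot\partial_Xu+\int_{\partial\Omega}T\n\cdot X.\label{poh}
\end{equation}
At boundary points where $X_n=X\cdot\n>0$, we have
\begin{equation}
\begin{split}
T\n\cdot X&=\tfrac12\big(|\nabla g|^2-|\partial_\n u|^2\big)X_n-\partial_\n u\cdot\partial_{X^\top}g\\
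&\le\tfrac12\Big(|\nabla g|^2X_n+\frac{|\partial_{X^\top}g|^2}{X_n}\Big)\le\frac{|\nabla g|^2|X|^2}{2X_n}.
\end{split}\label{bdry}
\end{equation}
Put $\vartheta(a,r)=(4\pi r)^{-1}\int_{B_r(a)}e_\eta(u)$.

\begin{lemma}\label{mono}
There are $r_0,c,C>0$ such that for all $a\in\Ob$ and almost all $r\le r_0$,
\begin{equation}
\frac d{dr}\Big[e^{C\sqrt r}\big(1+\vartheta(a,r)\big)\Big]\ge\frac cr\int_{\partial B_r(a)}|\partial_ru|^2+\frac c{r^2}\int_{B_r(a)}F_\eta(u).\label{mon}
\end{equation}
\end{lemma}

\begin{proof}
Extend $\n$ smoothly to $\Ob$. By the exterior ball condition, for a large constant $K$ the field $X=(x-a)+K|x-a|^2\n(x)$ satisfies $X_n\ge|x-a|^2$ on $\partial\Omega$. Also $|X|\le C|x-a|$ and $|\nabla X-I|\le C|x-a|$. By \eqref{bdry}, $T\n\cdot X\le C$ on $\partial\Omega$. Apply the divergence theorem on $\Omega\cap B_r(a)$. With $m(r)=4\pi r\vartheta(a,r)$, this gives
\[
(1-Cr)m+2\int_{B_r}F_\eta+r\int_{\partial B_r}|\partial_ru|^2\le(1+Cr)\,r\,m'+Cr\,m^{1/2}+Cr^2 .
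\]
Since $4\pi\vartheta'=(rm'-m)/r^2$, we conclude that $\vartheta'+Cr^{-1/2}(1+\vartheta)$ is at least the right-hand side of \eqref{mon}.
\end{proof}

The rescaled map $w(y)=u(a+ry)$ solves an equation of the same form with parameter $\eta/r$, and its molecular field has $L^2$ norm $r^{1/2}\|h\|$.

\begin{lemma}\label{eps}
There is $\varepsilon_0\in(0,r_0)$ with the following property. If $a\in\Ob$, $r\le\varepsilon_0$ and $\vartheta(a,r)\le\varepsilon_0$, then $w=u(a+r\,\cdot)$ satisfies
\[
\|w\|_{H^2(B_{1/8})}+\|f_{\eta/r}(w)\|_{L^2(B_{1/8})}\le C.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $w$ be a rescaling of $u$ about a point of $\Ob$ at a small scale, with parameter $\eta'$ and molecular field $h'$. Suppose that $\int_{B_2}(|\nabla w|^4+e_{\eta'}(w))\le C_1$. We claim that $\|w\|_{H^2(B_1)}+\|f_{\eta'}(w)\|_{L^2(B_1)}\le C(C_1)$.

By Morrey's inequality, $w$ is uniformly H\"older continuous on $B_{7/4}$. If $|w|<\frac12$ somewhere in $B_{7/4}$, the bound on $\int F_{\eta'}$ forces $\eta'\ge c$, and $f_{\eta'}(w)$ is bounded by \eqref{inf}. Otherwise, $\phi=|w|^2-1$ vanishes on the boundary of the domain and satisfies
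\[
\Delta\phi-2\eta'^{-2}|w|^2\phi=2|\nabla w|^2+2w\cdot h',\qquad |w|\ge\tfrac12\ \text{ in }B_{7/4}.
\]
Testing with $\eta'^{-2}\zeta^2\phi$, for a cut-off function $\zeta$, gives
\[
\int_{B_{3/2}}\eta'^{-4}\phi^2\le C\int_{B_2}\big(|\nabla w|^4+|h'|^2+F_{\eta'}(w)\big).
\]
In both cases $f_{\eta'}(w)$ is bounded in $L^2(B_{3/2})$, and the claim follows from the $H^2$ estimate for the Dirichlet problem.

\textbf{Step 2.} By \eqref{mon}, $\vartheta(x,s)\le C\sqrt{\varepsilon_0}$ for $x\in\Ob\cap\overline B_{r/2}(a)$ and $s\le r/2$. The function
\[
\rho(x)=\sup\Big\{s\le r:\ s\int_{B_s(x)}|\nabla u|^4\le1\Big\}
\]
is positive and $1$-Lipschitz. Let $x_1$ maximize $(r/2-|x-a|)/\rho(x)$ over $\Ob\cap\overline B_{r/2}(a)$, and suppose that the maximum is at least $8$. Put $s=\rho(x_1)$. Then $\rho\ge s/2$ on $B_{4s}(x_1)$, so $w=u(x_1+s\,\cdot)$ satisfies the hypothesis of Step 1, and $\int_{B_1}|\nabla w|^4=1$. On the other hand, on $B_1$,
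\[
\|\nabla w\|_{L^4}\le\|\nabla w\|_{L^2}^{1/4}\|\nabla w\|_{L^6}^{3/4}\le C\varepsilon_0^{1/16},
\]
which is a contradiction for small $\varepsilon_0$. Thus $\rho\ge r/32$ on $B_{r/4}(a)$, and Step 1 at the scale $r/64$ finishes the proof.
\end{proof}

Under the bounds of Lemma \ref{eps}, the energy densities of a sequence converge strongly in $L^1(B_{1/8})$ along a subsequence. If the parameters $\eta'$ tend to zero, the maps converge uniformly to a unit vector field, and the potential term disappears because $F_{\eta'}\le\eta'^2|f_{\eta'}|^2$ where $|w|\ge\frac12$. We record what this means for configurations.

\begin{lemma}\label{conf}
Consider configurations of slope less than $\Lambda$, and put $\vartheta_\mu(a,r)=\mu(B_r(a))/(4\pi r)$.

{\rm(a)} The function $e^{C\sqrt r}(1+\vartheta_\mu(a,r))$ is nondecreasing on $(0,r_0)$. Hence $\Theta_\mu$ exists and $\mu$ has no atoms.

{\rm(b)} A sequence $(u_n,\mu_n)$ of bounded mass has a subsequence converging weakly to a configuration $(u,\mu)$, with $\sll(u,\mu)\le\liminf\sll(u_n,\mu_n)$. If $x_n\to x$ in $\Ob$ and $r_n\to0$, then along this subsequence
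\begin{equation}
\limsup\Theta_{\mu_n}(x_n)\le\limsup\vartheta_{\mu_n}(x_n,r_n)\le\Theta_\mu(x).\label{usc}
\end{equation}

{\rm(c)} If $r<\varepsilon_0$ and $\vartheta_\mu(a,r)<\varepsilon_0/2$, then $\mu=\frac12|\nabla u|^2dx$ on $B_{r/16}(a)$, and $u(a+r\,\cdot)$ is bounded in $H^2(B_{1/16})$ by a constant. On the relatively open set $\{\Theta_\mu=0\}$ the $L^2$ norm of $\tau(u)$ is at most $\sll(u,\mu)$.
\end{lemma}

\begin{proof}
Part (a) is the limit of \eqref{mon}. Part (b) follows from a diagonal argument and (a). For (c), apply Lemma \ref{eps} at the radius $r/2$ to an approximating sequence $u_k$. If $h_k\rightharpoonup h$, the identity $u_k\times\Delta u_k=u_k\times h_k$ passes to the limit and gives $|\tau(u)|\le|h|$.
\end{proof}

Since $q\in L^2(0,\infty)$, there are times $t_n\to\infty$ at which \eqref{q2} holds and $q(t_n)\to0$. By Lemma \ref{conf}(b), every limit solution therefore has an asymptotic state.

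\section{Configurations of Density Less Than Two}

Let $u_k$ be admissible maps of bounded energy, with parameters $\eta_k$. A \emph{blow-up sequence} is a sequence $w_k=u_k(a_k+r_k\,\cdot)$ with $r_k\to0$ and $\dist(a_k,\Omega)\le r_k$. Along a subsequence, the rescaled domains $\Omega_k$ converge to a set $D$, which is $\R^3$ or a half-space with outer normal $\n_0$. In the second case the boundary values converge to a constant unit vector. By \eqref{inf} and \eqref{mon} we may assume that $w_k\rightharpoonup w$ locally in $H^1$, and that the energy densities $e_k$ and the stresses converge to measures $m$ and $\mathsf T$. We claim that
\begin{equation}
\int\nabla X:d\mathsf T\le0\qquad\text{for all }X\in C^1_c(\R^3;\R^3)\text{ with }X\cdot\n_0\ge0\text{ on }\partial D.\label{var}
\end{equation}
If $D=\R^3$ there is no condition on $X$, and this is the limit of \eqref{poh}. Otherwise, apply \eqref{poh} to $X+\epsilon\psi\n_0$, where $\psi\ge0$ is a cut-off function equal to $1$ on the support of $X$. For large $k$ its normal component on $\partial\Omega_k$ is at least $\epsilon\psi/2$. By \eqref{bdry}, the boundary term is at most $Cr_k^2/\epsilon$. Let $k\to\infty$ and then $\epsilon\to0$.

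\begin{lemma}\label{cones}
Consider a blow-up sequence with $\eta_k/r_k\to0$, such that either $a_k\to a\in\Omega$ or $a_k=a\in\partial\Omega$. Suppose that $m(B_R)=4\pi\Theta R$ for all $R>0$, where $0<\Theta<2$. Then $a\in\Omega$, $\Theta=1$, $w\in\Hh$ and $m=|y|^{-2}dy$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The limit is a cone.} Integrating \eqref{mon} between $R_1r_k$ and $R_2r_k$, we see that $y\cdot\nabla w_k\to0$ in $L^2_{loc}$ and that the potential energy tends to zero locally. Hence $\tr\mathsf T=m$ and $\mathsf Ty=y\,m$. Taking $X=\pm\psi(y)y$ in \eqref{var} gives $\int(\psi+y\cdot\nabla\psi)\,dm=0$ for all test functions $\psi$. So in polar coordinates $m=dr\otimes\sigma$, where $\sigma$ is a measure on $\Sp$ of mass $4\pi\Theta$.

Next take $X=\phi(|y|)\,b$, where $b\in\R^3$ and $\phi$ decreases from $1$ to $0$. This yields $b\cdot\int\omega\,d\sigma(\omega)\ge0$ whenever $X$ is allowed in \eqref{var}. If $a\in\Omega$, then
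\begin{equation}
\int_{\Sp}\omega\,d\sigma(\omega)=0.\label{bal}
\end{equation}
If $a\in\partial\Omega$, we take $b=\n_0$. Since $\omega\cdot\n_0\le0$ on the support of $\sigma$, it follows that $\sigma$ is carried by the circle $\omega\cdot\n_0=0$.

\textbf{Step 2. The measure $\sigma$ has no atoms.} We first observe that any further blow-up of $u_k$, with centers at distance $O(r_k)$ from $a_k$ and at scales $o(r_k)$, has a limit measure $m'$ with
\begin{equation}
m'(B_R)\le4\pi\Theta R+C\qquad\text{for all }R>0.\label{up}
\end{equation}
Indeed, apply \eqref{mon} at the point of $\Ob$ nearest to the center, up to the radius $Lr_k$, and let $L\to\infty$.

Suppose that $\sigma$ has an atom of weight $c_0>0$, which we may place at $e_3$. In the boundary case $e_3\perp\n_0$. The tangent measure of $m$ at $e_3$ is $c_0$ times the length measure on the $y_3$-axis. Near $e_3$ we have $|\partial_3w_k|\le|\partial_rw_k|+C|y-e_3||\nabla w_k|$. A diagonal argument therefore gives a new blow-up sequence, again written $w_k$, whose energy densities converge to this tangent measure and for which $\partial_3w_k\to0$ in $L^2_{loc}$.

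Write $y=(y',y_3)$. By the weak type estimate for the maximal function, there are $z_k\in(-1,1)$ such that
\begin{equation}
\sup_{0<s<1}\frac1s\int_{\{|y'|<2,\ |y_3-z_k|<s\}}|\partial_3w_k|^2\to0.\label{max}
\end{equation}
Let $Q_k(s)=\max_{|y'|\le1}s^{-1}\int_{B_s(y',z_k)}e_k$. This function is continuous and tends to zero as $s\to0$, while $\liminf_kQ_k(s)\ge2c_0$ for fixed $s$. Put $\varepsilon_1=\min\{c_0,\varepsilon_0\}$. Choose $s_k\to0$ with $Q_k(s_k)=\varepsilon_1$, and let the maximum be attained at $y_k'$. By \eqref{mon}, every limit point of $(y_k',z_k)$ lies in the support of the limit measure. Hence $y_k'\to0$.

Blow up once more, at $(y_k',z_k)$ and at the scale $s_k$. Call the limits $w',m',\mathsf T',D'$. Then
\[
m'(\overline B_1)\ge\varepsilon_1,\qquad m'(B_1(y',0))\le\varepsilon_1\quad\text{for all }y'\in\R^2 .
\]
By \eqref{max}, $\partial_3w'=0$ and $\mathsf T'e_3=m'e_3$. The fields $X=\pm\psi e_3$ are allowed in \eqref{var}, so $m'$ is invariant under translations along $e_3$. Thus all unit balls have measure at most $\varepsilon_1$, and Lemma \ref{eps} applies at every point of $\overline{D'}$. The convergence is therefore strong, and $m'$ is the energy measure of $w'$.

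Regard $w'$ as a map on a plane or a half-plane. In the latter case it equals a constant unit vector on the boundary. Its two-dimensional energy $E'$ is positive, and \eqref{up} gives $2E'\le4\pi\Theta$, so $E'<4\pi$. Let $\eta'\in[0,\infty]$ be the limit of the rescaled parameters.

If $\eta'>0$, then $\Delta w'=f_{\eta'}(w')$, where $f_\infty=0$. The two-dimensional Pohozaev identity, centered on the boundary if there is one, gives $\int F_{\eta'}(w')=0$. So $w'$ is a bounded harmonic function with constant boundary values, and hence is constant.

If $\eta'=0$, then $w'$ is a smooth harmonic map into $\Sp$. On the plane it extends to a harmonic sphere \cite{SaU}, which is constant because its energy is less than $4\pi$. On a half-plane we use Lemaire's argument \cite{Le}. The Hopf differential is holomorphic, integrable and real on the boundary, so it vanishes by reflection. Then $\nabla w'=0$ on the boundary, and $w'$ is constant by unique continuation.

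In every case $E'=0$, which is a contradiction.

\textbf{Step 3.} Since $\sigma$ has no atoms, $m(B_s(y))=o(s)$ for each $y\ne0$. By Lemma \ref{eps}, $m=\frac12|\nabla w|^2dy$. In the boundary case $m$ is also carried by a plane, so $m=0$, contrary to $\Theta>0$. Hence $a\in\Omega$, and $w=\varphi(\hat y)$ for a smooth harmonic map $\varphi:\Sp\to\Sp$ of energy $4\pi\Theta\in(0,8\pi)$. Such a map is a conformal diffeomorphism, and $\Theta=1$. It is a conformal dilation along some axis followed by an orthogonal map. Unless the dilation is trivial, $|\nabla\varphi|^2$ is strictly monotone along that axis, which contradicts \eqref{bal} (cf. \cite{BCL}).
\end{proof}

\begin{corollary}\label{near}
Let $(u_n,\mu_n)$ be configurations of bounded mass and slope. Let $r_n\to0$, and let either $a_n\to a\in\Omega$ or $a_n=a\in\partial\Omega$. Suppose that $\vartheta_{\mu_n}(a_n,Rr_n)\to\Theta\in(0,2)$ for every $R>0$. Then $a\in\Omega$ and $\Theta=1$. Moreover, $\Theta_{\mu_n}=0$ on $a_n+r_n\overline A$ for large $n$, and
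\[
\dist_{H^2(A)}\big(u_n(a_n+r_n\,\cdot),\Hh\big)\to0 .
\]
\end{corollary}

\begin{proof}
It suffices to argue along subsequences. Approximate each configuration closely enough by an admissible map and apply Lemma \ref{cones}. The rescaled measures $\mu_n$ converge to $|y|^{-2}dy$, and $w_n=u_n(a_n+r_n\,\cdot)$ converges in $L^2_{loc}$ to an element of $\Hh$. By Lemma \ref{conf}(c), the density vanishes near $a_n+r_n\overline A$, and $w_n$ is bounded in $H^2$ on a neighborhood of $\overline A$. There $\Delta w_n=\tau(w_n)-|\nabla w_n|^2w_n$ converges in $L^2$, so $w_n$ converges in $H^2(A)$.
\end{proof}

\begin{proposition}\label{struct}
If a configuration satisfies $\Theta_\mu<2$ on $\Ob$, then $u$ is a hedgehog map with singular set $\{\Theta_\mu>0\}$, and $\Theta_\mu=1$ on this set. Moreover, $\mu=\frac12|\nabla u|^2dx$ and $\|\tau(u)\|\le\sll(u,\mu)$.
\end{proposition}

\begin{proof}
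Apply Corollary \ref{near} to the constant sequence, at a point of positive density and with arbitrary $r_n\to0$. The point lies in $\Omega$, has density $1$, is isolated in $\{\Theta_\mu>0\}$, and is a hedgehog singularity. The set $\{\Theta_\mu>0\}$ is closed, and therefore finite. The remaining claims follow from Lemma \ref{conf}(a),(c).
\end{proof}

\section{The \L ojasiewicz--Simon Inequality}

\subsection{Expansion at a point defect}

On fields $w$ with $w\cdot\hat y=0$, the linearization of $\tau$ at $\hat y$ is
\begin{equation}
Lw=\Delta w+\frac2{r^2}w+2(\nabla\hat y:\nabla w)\hat y=w_{rr}+\frac2rw_r-\frac1{r^2}Jw .\label{L}
\end{equation}
Here $J+2$ is the Hodge Laplacian on tangent vector fields of $\Sp$. The eigenvalues of $J$ are $\ell(\ell+1)-2$, $\ell\ge1$, and its kernel is the six-dimensional space of conformal vector fields. The $\ell$-th mode of a solution of $Lw=0$ is a combination of $r^{p_\ell^+}$ and $r^{p_\ell^-}$, where
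\begin{equation}
p_\ell^\pm=-\tfrac12\pm\sqrt{\ell(\ell+1)-\tfrac74}.\label{roots}
\end{equation}
Thus $p_1^+=0$, $p_\ell^+>\frac32$ for $\ell\ge2$, and $p_\ell^-\le-1$ for all $\ell$.

We use the weighted norm
\[
\|w\|_{W(B_r)}^2=\int_{B_r}\big(|\nabla^2w|^2+|y|^{-2}|\nabla w|^2+|y|^{-4}|w|^2\big)dy .
\]
Write $w_j=w(2^{-j}\,\cdot)$. For $r=2^{-j_0}$, this quantity is comparable to $\sum_{j\ge j_0}2^j\|w_j\|_{H^2(A)}^2$.

\begin{lemma}\label{decay}
There are absolute constants $\varepsilon_2,C>0$ with the following property. Let $u:B_1\setminus\{0\}\to\Sp$ satisfy $\tau(u)\in L^2(B_1)$. Suppose that $\dist_{H^2(A)}(u_j,\Hh)$ is at most $\varepsilon_2$ for all $j\ge0$ and tends to zero as $j\to\infty$. Then there is $O\in O(3)$ such that
\[
\|u-O\hat y\|_{W(B_r)}\le C\big(r^{1/2}+\|\tau(u)\|_{L^2(B_1)}\big),\qquad 0<r\le1.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M\subset H^2(A)$ consist of the maps $\varphi(\hat y)$, where $\varphi$ is a conformal diffeomorphism of $\Sp$. Its closed bounded subsets are compact. So $\delta_j=\dist_{H^2(A)}(u_j,\mathcal M)$ is attained at some $\varphi_j$, which lies within $2\varepsilon_2$ of $\Hh$. Consecutive annuli overlap, and hence
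\begin{equation}
\|\varphi_{j+1}-\varphi_j\|_{H^2(A)}\le C(\delta_j+\delta_{j+1}).\label{chain}
\end{equation}
Put
\[
S_j=\sup_{i\ge j}\delta_i,\qquad t_j=\sup_{i\ge j}\|\tau(u_i)\|_{L^2(A)} .
\]

\textbf{Step 1.} We claim that there are $K\in\mathbb N$ and $\varepsilon_2,C>0$ such that
\begin{equation}
S_{j+K}\le2^{-K}S_j+Ct_j\qquad\text{for all }j\ge0.\label{iter}
\end{equation}
By scaling and the monotonicity of $S_j$ and $t_j$, it is enough to prove that $\delta_K\le2^{-K}S_0+Ct_0$. Fix $K\ge2$ and suppose that this fails for all choices of $\varepsilon_2$ and $C$. We obtain maps $u^n$ with $S_0^n\to0$, $t_0^n/S_0^n\to0$ and $\delta_K^n>2^{-K}S_0^n$. After composing with orthogonal maps, we may assume that $\varphi_0^n\to\hat y$.

Set $w^n=(u^n-\varphi_0^n)/S_0^n$. By \eqref{chain}, $\|w^n_j\|_{H^2(A)}\le C(1+j)$. Along a subsequence, $w^n\to w$ weakly in $H^2_{loc}(B_1\setminus\{0\})$, and hence strongly in $W^{1,4}_{loc}$. Since $\tau(\varphi_0^n)=0$,
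\[
\Delta w^n=\frac{\tau(u^n)}{S_0^n}-\big(\nabla(u^n+\varphi_0^n):\nabla w^n\big)u^n-|\nabla\varphi_0^n|^2w^n .
\]
The right-hand side converges in $L^2_{loc}$. So $w^n\to w$ strongly in $H^2_{loc}$, and $Lw=0$. Also $w\cdot\hat y=0$, because $w^n\cdot(u^n+\varphi_0^n)=0$.

The field $w$ grows at most logarithmically at the origin, so it contains none of the modes $r^{p_\ell^-}$. By \eqref{roots} and interior estimates, there is a conformal vector field $\xi$ with
\[
\|w_K-\xi(\hat y)\|_{H^2(A)}\le C_02^{-3K/2},
\]
where $C_0$ does not depend on $K$. Compose $\varphi_0^n$ with the flow of $\xi$ at time $S_0^n$. This gives an element of $\mathcal M$ equal to $\varphi_0^n+S_0^n\xi+o(S_0^n)$. Hence $\delta_K^n\le(C_02^{-3K/2}+o(1))S_0^n$. This is a contradiction if $C_02^{-K/2}<1$, and \eqref{iter} follows.

\textbf{Step 2.} We have $\|\tau(u_i)\|_{L^2(A)}^2=2^{-i}\|\tau(u)\|^2_{L^2(2^{-i}A)}$. So $c_j=2^{j/2}t_j$ satisfies
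\[
\sum_jc_j^2\le\sum_j\sum_{i\ge j}2^{j-i}\|\tau(u)\|^2_{L^2(2^{-i}A)}\le4\|\tau(u)\|^2_{L^2(B_1)} .
\]
Iterating \eqref{iter}, we find that $b_j=2^{j/2}S_j$ obeys $b_j\le C2^{-j/2}+C\sum_{i\le j}2^{-(j-i)/2}c_i$. By Young's inequality,
\[
\Big(\sum_{j\ge j_0}b_j^2\Big)^{1/2}\le C\big(2^{-j_0/2}+\|\tau(u)\|_{L^2(B_1)}\big).
\]
By \eqref{chain}, $\varphi_j$ converges. Its limit is some $O\hat y\in\Hh$, because $\dist(u_j,\Hh)\to0$. Finally,
\[
2^{j/2}\|u_j-O\hat y\|_{H^2(A)}\le C\sum_{i\ge j}2^{-(i-j)/2}b_i ,
\]
and a second use of Young's inequality completes the proof.
\end{proof}

\subsection{An analytic chart}

Fix a hedgehog equilibrium $u_*$ with singular set $\Sigma=\{a_1,\dots,a_N\}$. It is smooth on $\Ob\setminus\Sigma$. By Lemma \ref{decay}, there are $O_i\in O(3)$ such that for small $r$
\begin{equation}
\|u_*(a_i+\cdot)-O_i\hat y\|_{W(B_r)}\le Cr^{1/2}.\label{ustar}
\end{equation}
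Let $\varrho=\min\{1,\dist(\cdot,\Sigma)\}$, and let $W$ be the Hilbert space with norm
\[
\|w\|_W^2=\int_\Omega\big(|\nabla^2w|^2+\varrho^{-2}|\nabla w|^2+\varrho^{-4}|w|^2\big)dx .
\]
It is contained in $H^2(\Omega)$, so it embeds compactly in $H^1(\Omega)$. Let $\mathcal B$ be the space of $\phi\in H^2_{loc}(\Ob\setminus\Sigma)$ for which $\|\phi(a_i+r\,\cdot)\|_{H^2(A)}$ stays bounded as $r\to0$, with the natural norm. Then $u_*\in\mathcal B$ and $W\subset\mathcal B$. Since $H^2(A)$ is an algebra, summation over dyadic annuli gives
\begin{equation}
\|\phi w\|_W+\|\phi\Delta w\|+\|w\Delta\phi\|+\big\||\nabla\phi||\nabla w|\big\|\le C\|\phi\|_{\mathcal B}\|w\|_W .\label{alg}
\end{equation}

Choose $\chi_i\in C_c^\infty(\Omega)$ with disjoint supports and with $\chi_i=1$ near $a_i$. Set
\[
Z=\{w\in W\cap H^1_0:\ w\cdot u_*=0\}\times(\R^3)^N\times(\R^3)^N .
\]
For small $z=(w,\xi,b)\in Z$, let $R_\xi(x)\in SO(3)$ be the rotation with rotation vector $\sum_i\chi_i(x)\xi_i$. Define
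\[
\Phi_b(x)=x+\sum_i\chi_i(x)b_i,\qquad V(z)=R_\xi\frac{u_*+w}{\sqrt{1+|w|^2}},\qquad U(z)=V(z)\circ\Phi_b^{-1}.
\]
With $\Gamma_b=\det\nabla\Phi_b\,(\nabla\Phi_b^T\nabla\Phi_b)^{-1}$, put
\begin{align*}
\mathcal F(z)&=E(U(z))=\frac12\int_\Omega\Gamma_b^{jk}\,\partial_jV\cdot\partial_kV\,dx,\\
G(z)&=V\times\partial_j(\Gamma_b^{jk}\partial_kV)\qquad\text{on }\Omega\setminus\Sigma .
\end{align*}
A change of variables shows that $|G(z)|=\det\nabla\Phi_b\;|\tau(U(z))|\circ\Phi_b$. Hence $\|G(z)\|$ and $\|\tau(U(z))\|$ are comparable.

\begin{lemma}\label{chart}
On a neighborhood of $0$ in $Z$, the following statements hold.

{\rm(a)} The maps $\mathcal F:Z\to\R$ and $G:Z\to L^2(\Omega;\R^3)$ are analytic, and $G(0)=0$. The map $U(z)$ is a hedgehog map with singular points $a_i+b_i$.

{\rm(b)} $\|\mathcal F'(z)\|_{Z^*}\le C\|G(z)\|$.

{\rm(c)} $G'(0)$ has finite-dimensional kernel and closed range.
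\end{lemma}

\begin{proof}
(a) By \eqref{alg} and the binomial series, $\mathcal N(w)=(u_*+w)(1+|w|^2)^{-1/2}-u_*$ is analytic with values in $W$. The coefficients $R_\xi$ and $\Gamma_b$ depend analytically on $\xi$ and $b$ in $C^2(\Ob)$. This proves the analyticity of $\mathcal F$, and that of $G$ away from $\Sigma$. Near $a_i$ the rotation $R_\xi$ is constant, $\Gamma_b=I$ and $u_*\times\Delta u_*=0$. So there
\[
G=R_\xi\big(u_*\times\Delta\mathcal N+\mathcal N\times\Delta u_*+\mathcal N\times\Delta\mathcal N\big),
\]
which is analytic with values in $L^2$ by \eqref{alg}. The last claim follows from \eqref{ustar} and $\mathcal N(w)\in W$.

(b) A variation $\dot z$ of $(w,\xi)$ produces a variation $\dot V\in H^1_0\cap L^\infty$ with $\dot V\cdot V=0$ and $\|\dot V\|\le C\|\dot z\|_Z$. We have $\int_{B_r(a_i)}|\nabla V|\le Cr^2$, so we may integrate by parts across $\Sigma$. This gives $|\mathcal F'(z)\dot z|\le\|G(z)\|\,\|\dot V\|$.

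For a variation $\dot b$ of $b$, put $X=(\sum_i\chi_i\dot b_i)\circ\Phi_b^{-1}$ and $T=\frac12|\nabla U|^2I-\nabla U\odot\nabla U$. The derivative of $\mathcal F$ is the inner variation $\int T:\nabla X$. Let $\zeta$ be a radial function that vanishes on $B_{1/4}$ and equals $1$ outside $B_1$, and let $\zeta_r=\prod_i\zeta((x-a_i-b_i)/r)$. Then
\[
\int\zeta_r\,T:\nabla X=\int\zeta_r\,\tau(U)\cdot\partial_XU-\int T\nabla\zeta_r\cdot X .
\]
Near each singular point $X$ is the constant $\dot b_i$, and the last integral is invariant under scaling. As $r\to0$ it therefore converges to its value for maps in $\Hh$. For these maps $T=|y|^{-2}\hat y\otimes\hat y$, and that value is zero by oddness. Hence
\[
\Big|\int T:\nabla X\Big|=\Big|\int\tau(U)\cdot\partial_XU\Big|\le C\|G(z)\|\,|\dot b| .
\]

(c) The variables $\xi$ and $b$ are finite-dimensional, so we need only consider $w$. We have $G'(0)(w,0,0)=u_*\times L_*w$, where
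\[
L_*w=\Delta w+|\nabla u_*|^2w+2(\nabla u_*:\nabla w)u_*
\]
is orthogonal to $u_*$. Since $W$ embeds compactly in $H^1$, it suffices to prove that
\begin{equation}
\|w\|_W\le C\big(\|L_*w\|+\|w\|_{H^1}\big)\qquad\text{for }(w,0,0)\in Z.\label{semi}
\end{equation}

Consider first the operator $L$ on $\R^3$. Substitute $w=r^{1/2}\phi(t,\omega)$ with $t=\log r$. Then $\|w\|_{W(\R^3)}$ is comparable to $\|\phi\|_{H^2(\R\times\Sp)}$, and by \eqref{L}
\[
\|Lw\|_{L^2(\R^3)}=\big\|(\partial_t^2+2\partial_t+\tfrac34-J)\phi\big\|_{L^2(\R\times\Sp)} .
\]
For $s\in\R$ and each eigenvalue $\lambda_\ell\in\{0,4,10,\dots\}$ of $J$, we have
\[
|-s^2+2is+\tfrac34-\lambda_\ell|\ge c(1+s^2+\lambda_\ell).
\]
By Plancherel's theorem, $\|w\|_{W(\R^3)}\le C\|Lw\|_{L^2(\R^3)}$ for all $w$ of finite norm with $w\cdot\hat y=0$.

Now let $w$ be orthogonal to $u_*$ and supported in $B_r(a_i)$. We may assume that $a_i=0$ and $O_i=I$. Put $w'=w-(w\cdot\hat y)\hat y$, and note that $w\cdot\hat y=w\cdot(\hat y-u_*)$. By \eqref{ustar} and \eqref{alg},
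\[
\|w-w'\|_W+\|L_*w-Lw'\|\le o(1)\|w\|_W\qquad\text{as }r\to0 .
\]
So $\|w\|_W\le C\|L_*w\|$ if $r$ is small. A partition of unity and the usual $H^2$ estimate away from $\Sigma$ give \eqref{semi}.
\end{proof}

\begin{lemma}\label{LSchart}
There is $\theta\in(0,\frac12)$ such that $|\mathcal F(z)-\mathcal F(0)|^{1-\theta}\le C\|\tau(U(z))\|$ for small $z\in Z$.
\end{lemma}

\begin{proof}
Let $\mathcal K=\ker G'(0)$, and let $\Pi$ be the orthogonal projection onto the range of $G'(0)$. The analytic implicit function theorem gives an analytic map $\psi:\mathcal K\to\mathcal K^\perp$, defined near $0$, with $\psi(0)=0$ and $\Pi G(k+\psi(k))=0$.

Let $z$ be small, with component $k$ in $\mathcal K$, and put $\bar z=k+\psi(k)$. Since $\Pi G'(0)$ is invertible on $\mathcal K^\perp$, we have $\|z-\bar z\|_Z\le C\|G(z)\|$. Hence $\|G\|\le C\|G(z)\|$ on the segment from $z$ to $\bar z$. By Lemma \ref{chart}(b), the analytic function $\mathcal F_0(k)=\mathcal F(k+\psi(k))$ satisfies
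\begin{equation}
|\mathcal F(z)-\mathcal F_0(k)|\le C\|G(z)\|^2,\qquad|\nabla\mathcal F_0(k)|\le C\|G(z)\|.\label{red}
\end{equation}
As $\mathcal K$ is finite-dimensional, the inequality of \L ojasiewicz \cite{Lo} gives $|\mathcal F_0(k)-\mathcal F_0(0)|^{1-\theta}\le C|\nabla\mathcal F_0(k)|$ near $0$, for some $\theta\in(0,\frac12)$. Together with \eqref{red}, this proves the lemma.
\end{proof}

\subsection{From the energy space to the chart}

\begin{proposition}\label{enter}
For every $\varepsilon>0$ there is $\beta>0$ such that every configuration with
\[
\|u-u_*\|_{L^{3/2}}\le\beta,\qquad|\mu|\le E(u_*)+\beta,\qquad\sll(u,\mu)\le\beta
\]
satisfies $\mu=\frac12|\nabla u|^2dx$, $\|\tau(u)\|\le\sll(u,\mu)$, and $u=U(z)$ for some $z$ with $\|z\|_Z<\varepsilon$.
\end{proposition}

\begin{proof}
Let $(u_n,\mu_n)$ satisfy the hypotheses with $\beta_n\to0$. We show that the conclusions hold for large $n$, with $z_n\to0$.

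Every weak limit of $\mu_n$ dominates $\frac12|\nabla u_*|^2dx$ and has mass at most $E(u_*)$. So $\mu_n\rightharpoonup\frac12|\nabla u_*|^2dx$. This measure has density $1$ on $\Sigma$ and $0$ elsewhere. By \eqref{usc}, $\Theta_{\mu_n}<2$ on $\Ob$ for large $n$. Proposition \ref{struct} now shows that $u_n$ is a hedgehog map, that $\mu_n$ is its energy measure, and that $\|\tau(u_n)\|\le\sll(u_n,\mu_n)\to0$.

By Lemma \ref{conf}(c) and the equation, the singular points of $u_n$ accumulate only on $\Sigma$, and $u_n\to u_*$ in $H^2_{loc}(\Ob\setminus\Sigma)$. The map $u_*$ has degree $\pm1$ on small spheres about $a_i$. Hence $u_n$ has a singular point $a_i^n\to a_i$, and $\Theta_{\mu_n}(a_i^n)=1$.

For any $r_n\to0$, \eqref{usc} gives $\vartheta_{\mu_n}(a_i^n,r_n)\to1$. Thus Corollary \ref{near} applies for every sequence of scales tending to zero. It follows that there is $s>0$ such that, for all large $n$, the map $u_n$ has no other singular point in $B_s(a_i^n)$ and
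\[
\dist_{H^2(A)}\big(u_n(a_i^n+r\,\cdot),\Hh\big)\le\varepsilon_2\qquad\text{for all }r\le s .
\]
Lemma \ref{decay}, applied at the scale $s$, provides $O_i^n\in O(3)$ with
\begin{equation}
\|u_n(a_i^n+\cdot)-O_i^n\hat y\|_{W(B_r)}\le C_s\big(r^{1/2}+\beta_n\big),\qquad r\le s.\label{tight}
\end{equation}
Compare \eqref{tight} with \eqref{ustar} on the annulus $rA$, and let $n\to\infty$ and then $r\to0$. This shows that $O_i^n\to O_i$.

Put $b_i^n=a_i^n-a_i$, and let $\xi_i^n\to0$ be the rotation vector of $O_i^nO_i^{-1}$. The maps $\tilde u_n=R_{\xi^n}^{-1}(u_n\circ\Phi_{b^n})$ converge to $u_*$ in $H^2_{loc}(\Ob\setminus\Sigma)$. By \eqref{tight} and \eqref{ustar}, the weighted norm of $\tilde u_n-u_*$ on $B_r(a_i)$ is at most $C(r^{1/2}+\beta_n)$. Hence $\tilde u_n-u_*\to0$ in $W$. Finally, set
\[
w_n=\frac{\tilde u_n}{\tilde u_n\cdot u_*}-u_* .
\]
This field is orthogonal to $u_*$, vanishes on $\partial\Omega$, and tends to zero in $W$ by \eqref{alg}. By construction, $u_n=U(w_n,\xi^n,b^n)$.
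\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Choose $\varepsilon$ so small that Lemma \ref{LSchart} holds for $\|z\|_Z<\varepsilon$, and take $\beta\le1$ from Proposition \ref{enter}. If $\sll(u,\mu)\le\beta$, then $|\mu|=\mathcal F(z)$, and \eqref{LS} follows from Lemma \ref{LSchart}. If $\sll(u,\mu)>\beta$, then \eqref{LS} holds with $C=(E(u_*)+1)/\beta$.

Suppose that \eqref{LSeta} fails, with the same constants and some $\delta>0$, along a sequence $\eta_k\to0$. Then the molecular fields are bounded in $L^2$, and a subsequence defines a configuration that violates \eqref{LS}.
\end{proof}

\section{Long-time Behavior}

\subsection{Convergence to equilibrium}

Let $u_*$ be a hedgehog equilibrium, and let $\theta,\beta$ be as in Theorem \ref{T4}; we may decrease $\beta$ if necessary. For a limit solution, put $Y(t)=\En(t)-E(u_*)$.

\begin{lemma}\label{trap}
There is $C_*$, depending only on $u_*$, $\beta$, $\nu$ and an upper bound for $\En(0)$, with the following property. Suppose that $Y(t)\ge0$ whenever $t\ge t_0$ and $\|d(t)-u_*\|_{L^{3/2}}\le\beta$, and that
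\[
0\le Y(t_0)\le\beta,\qquad\|d(t_0)-u_*\|_{L^{3/2}}+C_*Y(t_0)^\theta<\beta .
\]
Then for all $t_0\le s\le t$,
\begin{equation}
\|d(t)-u_*\|_{L^{3/2}}<\beta,\qquad\|d(t)-d(s)\|_{L^{3/2}}\le C_*Y(s)^\theta,\label{len}
\end{equation}
and $Y^{1-\theta}\le Cq$ almost everywhere on $(t_0,\infty)$.
\end{lemma}

\begin{proof}
Let $[t_0,t_1)$ be the maximal interval on which $\|d(t)-u_*\|_{L^{3/2}}<\beta$. There $0\le Y\le\beta$, so Theorem \ref{T4} applies to almost every $(d(t),\mu_t)$. Since $\|v\|$ is bounded and $2(1-\theta)\ge1$, \eqref{q2} gives
\[
Y^{1-\theta}\le\|v\|^{2(1-\theta)}+\big|\,|\mu_t|-E(u_*)\big|^{1-\theta}\le Cq .
\]
By \eqref{q1}, $Y$ is nonincreasing and $-Y'\ge q^2$ almost everywhere. Hence $-(Y^\theta)'\ge cq$ almost everywhere on $\{Y>0\}$, while $q=0$ almost everywhere on the interval where $Y=0$. Because $Y^\theta$ is monotone, we may integrate to get $c\int_s^tq\le Y(s)^\theta$. With \eqref{q1}, this is the second inequality of \eqref{len} on $[t_0,t_1)$. Taking $s=t_0$ shows that $t_1=\infty$.
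\end{proof}

Now assume the hypotheses of Theorem \ref{T1}. By Proposition \ref{struct}, $d_\infty$ is a hedgehog equilibrium and $E(d_\infty)=|\mu|=\lim_{t\to\infty}\En(t)$. Take $u_*=d_\infty$. Then $Y$ decreases to zero, and $d(t_n)\to d_\infty$ along a sequence $t_n\to\infty$. So Lemma \ref{trap} applies with $t_0$ equal to a late term of this sequence. Letting $t\to\infty$ along the sequence in \eqref{len}, we obtain
\begin{equation}
\|d(s)-d_\infty\|_{L^{3/2}}\le C_*Y(s)^\theta\qquad\text{for }s\ge t_0.\label{conv}
\end{equation}
In particular, the whole trajectory converges to $d_\infty$.

\subsection{Estimates on the convergence rate}

Lemma \ref{trap} gives $Y'\le-cY^{2(1-\theta)}$ almost everywhere on $(t_0,\infty)$. As long as $Y>0$, the function $Y^{2\theta-1}$ is nondecreasing and its derivative is bounded below by a positive constant. Therefore
\begin{equation}
Y(t)\le C(1+t)^{-\frac1{1-2\theta}},\qquad t\ge0.\label{Yrate}
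\end{equation}
Together with \eqref{conv}, this proves \eqref{rate1}.

For the energy norm, let $u\in H^1_g$ and $\phi=u-u_*$. Test the equation for $u_*$ with $\phi$, and use $2u_*\cdot\phi=-|\phi|^2$. This gives
\[
\|\nabla\phi\|^2=2\big(E(u)-E(u_*)\big)+\int_\Omega|\nabla u_*|^2|\phi|^2 .
\]
The $H^2$ bounds on annuli and elliptic regularity give $|\nabla u_*|\le C/\varrho$. Since $|\phi|\le2$, the last integral is at most $Cr+Cr^{-2}\|\phi\|_{L^{3/2}}^{3/2}$ for every $r>0$. Choosing $r=\|\phi\|_{L^{3/2}}^{1/2}$, we get
\begin{equation}
\|\nabla(u-u_*)\|^2\le2\big(E(u)-E(u_*)\big)+C\|u-u_*\|_{L^{3/2}}^{1/2}.\label{H1}
\end{equation}
As $\mathcal D\ge0$, it follows that for all $t$
\begin{equation}
\|v(t)\|^2+\|\nabla(d(t)-u_*)\|^2\le2Y(t)+C\|d(t)-u_*\|_{L^{3/2}}^{1/2}.\label{H2}
\end{equation}
Now \eqref{rate2} follows from \eqref{Yrate} and \eqref{rate1}.

Finally, fix $\varepsilon>0$. By Proposition \ref{enter} and \eqref{q2}, there are $T_\varepsilon,c_\varepsilon>0$ with the following property. For almost every $t\ge T_\varepsilon$ with $q(t)\le c_\varepsilon$, we have $\mathcal D(t)=0$ and $d(t)=U(z)$ with $\|z\|_Z<\varepsilon$. Let $I_\varepsilon$ be the set of all other times. For $T\ge T_\varepsilon$,
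\[
|I_\varepsilon\cap(T,\infty)|\le c_\varepsilon^{-2}\int_T^\infty q^2\le c_\varepsilon^{-2}\,Y(T).
\]
In view of \eqref{Yrate} and Lemma \ref{chart}(a), this finishes the proof of Theorem \ref{T1}. \hfill$\square$

\subsection{Initial data near a local minimizer}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $u_*=d_*$. After decreasing $\beta$, we have
\begin{equation}
E(u)\ge E(d_*)\qquad\text{for all }u\in H^1_g\text{ with }\|u-d_*\|_{L^{3/2}}\le\beta.\label{locmin}
\end{equation}
Otherwise a sequence of maps of smaller energy would converge to $d_*$ in $L^{3/2}$. It would then converge strongly in $H^1$, contradicting local minimality.

Since $\En(t)\ge E(d(t))$, Lemma \ref{trap} applies with $t_0=0$ when $\delta$ is small. It gives
\begin{equation}
\|d(t)-d_0\|_{L^{3/2}}\le C_*\big(\En(0)-E(d_*)\big)^\theta\qquad\text{for all }t\ge0.\label{drift}
\end{equation}
Together with \eqref{H2}, this proves the stability statement.

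Let $(d_\infty,\mu)$ be an asymptotic state. It has slope zero, and it satisfies $\|d_\infty-d_*\|_{L^{3/2}}<\beta$ and $|\mu|\le E(d_*)+\beta$. By Proposition \ref{enter}, $d_\infty=U(z)$ is a hedgehog equilibrium with the same number of singular points as $d_*$, and $\mu$ is its energy measure. So $\Theta_\mu\le1$, and Theorem \ref{T1} applies. By \eqref{LS}, $E(d_\infty)=E(d_*)$. By \eqref{locmin}, $d_\infty$ is a local minimizer.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Minimizing sequences have subsequences that converge strongly in $H^1$. So the set of minimizers is compact, and every map with a small energy deficit is close to it. It therefore suffices to treat $u$ near one minimizer $d_*$.

Take any limit solution with data $(0,u)$. By Theorem \ref{T2} and \eqref{drift}, its limit $u'$ is a minimizer, and $\|u-u'\|_{L^{3/2}}\le C(E(u)-E_{\min})^\theta$. Moreover, $u'=U(z)$ with $z$ small, so the $H^2$ bounds for $u'$ on annuli about its singular points are uniform. Thus \eqref{H1} holds with $u'$ in place of $u_*$, with a uniform constant. This gives the claim with $\kappa=\theta/4$.
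\end{proof}

\subsection{Arbitrary initial data}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $(u,\mu)$ be any configuration of slope zero. Choose approximating maps $u_k$ with $\|h_k\|\to0$. Fix $a\in\Ob$, and apply \eqref{poh} to $u_k$ with
\[
X_r=\frac{x-a}{\max\{r,|x-a|\}} .
\]
Inside $B_r(a)$ we have $T:\nabla X_r=(e_{\eta_k}+2F_{\eta_k})/r$. Outside we have $T:\nabla X_r=(|\partial_ru_k|^2+2F_{\eta_k})/|x-a|\ge0$. By strict convexity, $X_r\cdot\n>0$ on $\partial\Omega\setminus\{a\}$. The middle expression in \eqref{bdry} is homogeneous of degree one in the vector field, and $|X_r|\le1$. Letting $k\to\infty$, we find that $\mu(B_r(a))/r$ is at most half the integral in \eqref{cone}. Hence $\Theta_\mu(a)<2$. So Theorem \ref{T1} applies to every limit solution.

Now let $\Omega$ be the unit ball, and let $g$ have Lipschitz constant $L_g$. The integrand in \eqref{cone} is at most $L_g^2(X_n+X_n^{-1})$, where
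\[
X_n=\frac{1-|a|^2+|x-a|^2}{2|x-a|}\ge\frac{|x-a|}2 .
\]
The function $s+s^{-1}$ decreases on $(0,1]$. For $|a|\le1$ we have
\[
\int_{\Sp}|x-a|\,dS=4\pi\Big(1+\frac{|a|^2}3\Big),\qquad\int_{\Sp}|x-a|^{-1}dS=4\pi .
\]
So the integral in \eqref{cone} is at most $\frac{32\pi}3L_g^2$, which is less than $16\pi$ when $L_g^2<\frac32$.
\end{proof}

\section{Remarks on Exponential Rates and Related Flows}

\begin{remark}\rm
If $G'(0)$ is injective, then \eqref{red} gives \eqref{LS} with $\theta=\frac12$, and all the rates in Theorem \ref{T1} become exponential.

This happens in the radial droplet, where $\Omega$ is the unit ball and $g(x)=x$. Taking $X=x$ in \eqref{poh} shows that every configuration of slope zero has mass at most $4\pi$. Since $\hat x=x/|x|$ is the unique minimizer and has energy $4\pi$ \cite{BCL}, the only asymptotic state is $\hat x$ with its energy measure. An element $(w,\xi,b)$ of $\ker G'(0)$ gives a solution
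\[
j=w+\chi\,\xi\times\hat x-\chi\,(b\cdot\nabla)\hat x
\]
of $Lj=0$ in the punctured ball that vanishes on the sphere. Since $w\to0$ at the origin, each angular mode of $j$ is a single power of $r$. This power is $r^0$ for the rotation fields, $r^{-1}$ for the gradient fields with $\ell=1$, and $r^{p_\ell^+}$ for $\ell\ge2$. The boundary condition forces $j=0$, and then $b=0$, $\xi=0$ and $w=0$. Thus every limit solution in the radial droplet converges exponentially to $(0,x/|x|)$ in $L^2\times H^1$, whatever its initial data.
\end{remark}

\begin{remark}\rm
The evolution equations enter the proofs only through Lemma \ref{slice}. That lemma also holds, with the same proof, for the Lin--Liu system \cite{LL}, in which the kinematic transport terms and the corresponding stresses are absent. It holds as well for the Ginzburg--Landau heat flow $d_t=\Delta d-f_\eta(d)$, with $v=0$. Hence Theorems \ref{T1}--\ref{T3} apply to the Ginzburg--Landau limits of the simplified Ericksen--Leslie system. They also apply to the weak solutions of the harmonic map heat flow from $\Omega\subset\R^3$ into $\Sp$ obtained by the penalty method of Chen and Struwe \cite{CS}, with Dirichlet data $g$. For that flow they extend Simon's convergence theorem to limits with hedgehog singularities.
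\end{remark}

\begin{thebibliography}{99}

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, Harmonic maps with defects, Comm. Math. Phys. \textbf{107} (1986), 649--705.

\bibitem{CR} C. Cavaterra and E. Rocca, On a 3D isothermal model for nematic liquid crystals accounting for stretching terms, Z. Angew. Math. Phys. \textbf{64} (2013), 69--82.

\bibitem{CS} Y. Chen and M. Struwe, Existence and partial regularity results for the heat flow for harmonic maps, Math. Z. \textbf{201} (1989), 83--103.

\bibitem{Ch} R. Chill, On the \L ojasiewicz--Simon gradient inequality, J. Funct. Anal. \textbf{201} (2003), 572--601.

\bibitem{EWW} T. Ekholm, B. White and D. Wienholtz, Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$, Ann. of Math. \textbf{155} (2002), 209--234.

\bibitem{GL} D. Gutwein and T. Langlais, Deformations of harmonic maps with conical singularities, arXiv:2609.20588.

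\bibitem{HJ} A. Haraux and M. A. Jendoubi, Decay estimates to equilibrium for some evolution equations with an analytic nonlinearity, Asymptot. Anal. \textbf{26} (2001), 21--36.

\bibitem{HL} R. Hardt and F.-H. Lin, Stability of singularities of minimizing harmonic maps, J. Differential Geom. \textbf{29} (1989), 113--123.

\bibitem{Le} L. Lemaire, Applications harmoniques de surfaces riemanniennes, J. Differential Geom. \textbf{13} (1978), 51--78.

\bibitem{Li} X. Li, Isolated singularities of harmonic maps with generic boundary data, arXiv:2609.29994.

\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, Ann. of Math. \textbf{149} (1999), 785--829.

\bibitem{LL} F.-H. Lin and C. Liu, Nonparabolic dissipative systems modeling the flow of liquid crystals, Comm. Pure Appl. Math. \textbf{48} (1995), 501--537.

\bibitem{LW16} F.-H. Lin and C. Wang, Global existence of weak solutions of the nematic liquid crystal flow in dimension three, Comm. Pure Appl. Math. \textbf{69} (2016), 1532--1571.

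\bibitem{Lo} S. \L ojasiewicz, Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels, in: Les \'Equations aux D\'eriv\'ees Partielles (Paris, 1962), CNRS, Paris, 1963, 87--89.

\bibitem{MRS} A. Malchiodi, M. Rupflin and B. Sharp, \L ojasiewicz inequalities near simple bubble trees, Amer. J. Math. \textbf{146} (2024).

\bibitem{PRS} H. Petzeltov\'a, E. Rocca and G. Schimperna, On the long-time behavior of some mathematical models for nematic liquid crystals, Calc. Var. Partial Differential Equations \textbf{46} (2013), 623--639.

\bibitem{Po} C.-C. Poon, Some new harmonic maps from $B^3$ to $S^2$, J. Differential Geom. \textbf{34} (1991), 165--168.

\bibitem{SaU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, Ann. of Math. \textbf{113} (1981), 1--24.

\bibitem{SU1} R. Schoen and K. Uhlenbeck, A regularity theory for harmonic maps, J. Differential Geom. \textbf{17} (1982), 307--335.

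\bibitem{SU2} R. Schoen and K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{SL} H. Sun and C. Liu, On energetic variational approaches in modeling the nematic liquid crystal flows, Discrete Contin. Dyn. Syst. \textbf{23} (2009), 455--475.

\bibitem{To04} P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, Ann. of Math. \textbf{159} (2004), 465--534.

\bibitem{To23} P. Topping, A rigidity estimate for maps from $S^2$ to $S^2$ via the harmonic map flow, Bull. Lond. Math. Soc. \textbf{55} (2023), 338--343.

\bibitem{WX} C. Wang and X. Xu, On the rigidity of nematic liquid crystal flow on $\mathbb S^2$, J. Funct. Anal. \textbf{266} (2014), 5360--5376.

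\bibitem{WXL} H. Wu, X. Xu and C. Liu, Asymptotic behavior for a nematic liquid crystal model with different kinematic transport properties, Calc. Var. Partial Differential Equations \textbf{45} (2012), 319--345.

\end{thebibliography}

\end{document}
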